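\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title[Sharp stability of minimal mass blowup]{Sharp stability for the classification of minimal mass blowup solutions to the focusing NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose a solution to the focusing, mass-critical nonlinear Schr\"odinger equation on $\R^d$, $d\geq1$, with data $u_0\in L^2$ does not scatter forward in time. We prove that $u_0$ lies within distance $C_d(\|u_0\|_{L^2}^2-\|Q\|_{L^2}^2)^{1/2}$ of the data of a soliton or a pseudoconformal soliton. The exponent is optimal. The case of equal masses is the classification that Dodson proved for $d\leq15$.
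\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the equation
\begin{equation}\label{nls}
iu_t+\Delta u+F(u)=0,\qquad F(u)=|u|^{4/d}u,\qquad u(0)=u_0\in L^2(\R^d).
\end{equation}
Throughout, $p=2+\frac4d$, $\|\cdot\|$ is the $L^2$ norm, $\dist$ is the $L^2$ distance, and $(f,f')=\operatorname{Re}\int f\overline{f'}$. By \cite{CW}, \eqref{nls} has a unique solution on a maximal interval $(T_-,T_+)$, and the mass $M(u)=\|u(t)\|^2$ is conserved. The quantity
\[
S(u)=\int_0^{T_+}\!\!\int|u|^p\,dx\,dt
\]
is finite exactly when $T_+=\infty$ and $u$ scatters forward. If $S(u)=\infty$, we say that $u$ blows up forward in time.

Let $Q$ be the positive radial solution of $\Delta Q+Q^{1+4/d}=Q$ in $H^1$, and put
\[
\delta=M(u_0)-M(Q),\qquad \delta_+=\max(\delta,0).
\]
Solutions with $\delta<0$ scatter \cite{D15}. To describe the case $\delta=0$, consider the group of unitary operators
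\begin{equation}\label{group}
(gv)(x)=\lambda^{-d/2}e^{i\gamma+i\xi\cdot y-ib|y|^2/4}v(y),\qquad y=\frac{x-x_0}{\lambda},
\end{equation}
where $\lambda>0$, $\gamma,b\in\R$ and $x_0,\xi\in\R^d$. Let $\Sigma$ be the orbit of $Q$, and let $\Sigma_0\subset\Sigma_+\subset\Sigma$ be the closed subsets where $b=0$ and $b\geq0$. Data in $\Sigma_0$ generate the solitons. Data in $\Sigma$ with $b>0$ generate the pseudoconformal solitons that blow up at a positive time. Those with $b<0$ scatter forward.

\begin{theorem}[Dodson \cite{D1,D2}]\label{tD}
Let $1\leq d\leq15$. If $\delta=0$ and $S(u)=\infty$, then $u_0\in\Sigma_+$.
\end{theorem}

Our main result replaces this implication by an inequality that holds for every mass and in every dimension.

\begin{theorem}\label{tmain}
For each $d\geq1$ there is a constant $C_d$ such that, for all $u_0\in L^2(\R^d)$,
\begin{equation}\label{main}
\dist(u_0,\Sigma_+)^2\leq C_d\big(\delta_++S(u)^{-2}\big).
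\end{equation}
In particular, if $u$ blows up forward in time, then
\[
\dist(u_0,\Sigma_+)\leq C_d^{1/2}\big(M(u_0)-M(Q)\big)^{1/2}.
\]
\end{theorem}

Taking $\delta=0$ and $S(u)=\infty$ gives Theorem \ref{tD} for all $d$, including $d\geq16$. Both powers on the right of \eqref{main} are optimal. In an equivalent norm adapted to the linearized flow, we also find the optimal constant as $\delta\to0$; see Section \ref{sopt}.

\begin{corollary}\label{cor}
If $u$ blows up forward in time, then $\limsup_{t\nearrow T_+}\dist(u(t),\Sigma_0)^2\lesssim\delta$. If $u$ blows up in both time directions, then $\dist(u(t),\Sigma_0)^2\lesssim\delta$ for all $t$.
\end{corollary}

Before Theorem \ref{tD}, the classification was known for finite time blowup in $H^1$ \cite{Me}, and under symmetry assumptions \cite{KLVZ,LZ}. For $\delta>0$, compactness and Theorem \ref{tD} show that blowup solutions are close to $\Sigma$ when $\delta$ is small and $d\leq15$, but give no rate. The results of \cite{Fan,Ds1,Ds2} above the ground state concern weak convergence along one sequence of times. For $H^1$ data with nonpositive energy, closeness to $\Sigma_0$ follows from the variational properties of $Q$, and is the starting point of \cite{MR}. Theorem \ref{tmain} assumes no regularity, symmetry or sign of the energy. It is a dynamical counterpart of the Bianchi--Egnell stability estimate for the Sobolev inequality \cite{BE}. It does not say whether $u(t)$ resolves into a soliton and radiation when $\delta>0$, and we leave that question open.

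The proof uses neither the energy nor a Morawetz estimate, except through the results quoted in Section \ref{sred}. Write $u=g(Q+\epsilon)$. In rescaled time, $\ell=1/\lambda$ approximately solves $\ell_{ss}=\mu\ell$, where $\mu$ is a positive multiple of $\delta-\|\epsilon\|^2$. We show that a norm of $\epsilon$ is almost conserved for times of order $1/\|\epsilon\|$. If $\|\epsilon\|^2\gg\delta$, then $\mu$ stays negative until $\ell$ vanishes, and this means that $u$ scatters.

Several ingredients have earlier sources. The equation for $\ell$ is familiar from the formal theory of self-focusing \cite{FP}. Modulation by the whole symmetry group follows \cite{W,KS}, and the comparison of modulated and unmodulated propagators is in the spirit of \cite{Be}. We also need to know that the linearized operator has no nonzero eigenvalues. For $d=1$ see \cite{Pe,KS}. Embedded eigenvalues are the subject of \cite{Kim}, and we claim no novelty for that part of Theorem \ref{tspec}. Our treatment of radial eigenfunctions uses a factorization of the kind found in \cite{CGNT}. We do not use the spectral property of \cite{MR}, which for $d\geq2$ has been checked only numerically and in low dimensions \cite{YRZ}.

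\section{Reduction to data near $\Sigma$}\label{sred}
Most of the paper is devoted to the following local statement.

\begin{theorem}\label{tloc}
There is $\eta_*>0$ such that \eqref{main} holds whenever $\dist(u_0,\Sigma)\leq\eta_*$.
\end{theorem}

The reduction uses two known results, both valid for all $d\geq1$.

\begin{theorem}[{\cite[Proposition 2.1]{TVZ} with \cite{D15}}]\label{tPS}
Let $u_n$ be solutions with $\limsup M(u_n)\leq M(Q)$. Suppose the integrals of $|u_n|^p$ before and after a time $t_n$ both tend to infinity. Then $M(u_n)\to M(Q)$, and a subsequence of $g_nu_n(t_n)$ converges in $L^2$ for suitable $g_n$ with $b=0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2]{Ds1}, \cite[Theorem 2]{Ds2}}]\label{tseq}
If $\delta=0$ and $S(u)=\infty$, then $\dist(u(t_n),\Sigma_0)\to0$ along a sequence $t_n\nearrow T_+$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{tmain} from Theorem \ref{tloc}]
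We claim that there are $\delta_0,S_0>0$ such that
\begin{equation}\label{claim}
\delta\leq\delta_0\ \text{ and }\ S(u)\geq S_0\quad\Longrightarrow\quad\dist(u_0,\Sigma)\leq\eta_*.
\end{equation}
This suffices, because \eqref{main} is trivial if $\delta\geq\delta_0$ or $S(u)\leq S_0$.

If the claim fails, there are $u_n$ with $\limsup M(u_n)\leq M(Q)$, $S(u_n)\to\infty$ and $\dist(u_n(0),\Sigma)>\eta_*$. Choose $t_n>0$ as in Theorem \ref{tPS}, and let $v$ be the solution whose data is the limit of $g_nu_n(t_n)$. By the stability lemma of \cite{TVZ}, $S(v)=\infty$. By Theorem \ref{tseq} and stability again, there are $t_n'\geq t_n$ such that $\dist(u_n(t_n'),\Sigma)<\eta_*$ and the integral of $|u_n|^p$ after $t_n'$ still tends to infinity. At some time in $(0,t_n')$ the distance equals $\eta_*$. Applying Theorem \ref{tloc} at that time and letting $n\to\infty$ gives $\eta_*=0$, a contradiction.
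\end{proof}

\section{The linearized operator}
Let $V=Q^{4/d}$ and $\Lambda=\frac d2+y\cdot\nabla$, and put
\[
L_-=-\Delta+1-V,\qquad L_+=L_--\tfrac4dV.
\]
For $v=v_1+iv_2$ define the real linear operators
\[
Lv=L_+v_1+iL_-v_2,\qquad \cH=-iL=\cH_0+\cV,\qquad \cH_0=-i(1-\Delta).
\]
Fix the weight $\chi=e^{-\langle y\rangle/(10d)}$, so that $V\lesssim\chi^3$.

We recall some facts from \cite{W,Kw,CGNT}. The function $Q$ is decreasing in $r=|y|$, $Q\sim cr^{-(d-1)/2}e^{-r}$, and $Q'/Q\to-1$. We have $L_-\geq0$ with kernel $\R Q$, and $L_+\geq0$ on $Q^\perp$. Moreover
\begin{equation}\label{alg}
L_+\partial_jQ=0,\quad L_+\Lambda Q=-2Q,\quad L_-(y_jQ)=-2\partial_jQ,\quad L_-(|y|^2Q)=-4\Lambda Q.
\end{equation}
Let $\varrho$ be the decaying radial solution of $L_+\varrho=|y|^2Q$. The generalized kernel of $\cH$ is
\[
\mathcal Z=\operatorname{span}_\R\{iQ,\ \Lambda Q,\ i|y|^2Q,\ \varrho,\ \partial_jQ,\ iy_jQ\}.
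\]
Its elements and their derivatives are $O(Q/\chi)$. The space $L^2_c=(i\mathcal Z)^\perp$ is an $\cH$-invariant complement of $\mathcal Z$, and
\begin{equation}\label{coer}
(Lv,v)\sim\|v\|_{H^1}^2\qquad\text{for } v\in L^2_c\cap H^1.
\end{equation}
Let $P_c$ be the projection onto $L^2_c$ along $\mathcal Z$.

\subsection{Absence of eigenvalues}
\begin{theorem}\label{tspec}
Let $\omega>0$, and let $\phi=(\phi_1,\phi_2)$ be a smooth solution of
\begin{equation}\label{eig}
L_+\phi_1=\omega\phi_2,\qquad L_-\phi_2=\omega\phi_1.
\end{equation}
Suppose that $\phi\in L^2$, or that $\omega=1$, $d\geq3$, and $\phi$ is radial and $O(r^{2-d})$. Then $\phi=0$.
\end{theorem}

In this subsection a dot denotes differentiation in $\tau=\log r$. Put
\[
h=\tfrac{d-2}2,\qquad z=-\dot Q/Q,\qquad w=z-\tfrac d2,\qquad W=r^2V.
\]
The equation for $Q$ gives
\begin{equation}\label{ode}
\dot w=z^2-2hz-r^2+W,\qquad \dot W=-\tfrac4dwW,\qquad \ddot w=(2w+2)\dot w-2r^2-\tfrac4dwW.
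\end{equation}

\begin{lemma}\label{lW}
We have $\dot w>\frac{2W}{d+1}$. Moreover, for some $c\in(0,1]$ and $\tau_*\in\R$,
\begin{equation}\label{sech}
W\leq\tfrac{d(d+1)}4\,c^2\sech^2\big(c(\tau-\tau_*)\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\rho=r^{d-2}Q^2$. By \eqref{ode},
\begin{align*}
\partial_\tau\big[\rho(\dot z-2z)\big]&=2\rho zr^2\big(z/r^2-\tfrac2dV\big),\\
\partial_\tau\big[\rho(\dot w-\tfrac{2W}{d+1})\big]&=\rho r^2\big(\tfrac{4}{d(d+1)}V(z+\tfrac d2)-2\big).
\end{align*}
Both brackets on the left vanish at $r=0$ and $r=\infty$. On a maximal interval where $\dot z>2z$, the function $z/r^2-\frac2dV$ is increasing, so the first bracket cannot rise from zero and return to zero. Hence $\dot z\leq2z$. Then
\[
\partial_\tau\big[V(z+\tfrac d2)\big]=V\big(\dot z-2z-\tfrac4dz^2\big)<0,
\]
so the second bracket first increases and then decreases. It is therefore positive.

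Let $\tau_*$ be the zero of $w$, and put $J=\frac{4w^2}{d^2}+\frac{4W}{d(d+1)}$. Then $\dot J=\frac8{d^2}w(\dot w-\frac{2W}{d+1})$, so $J\geq J(\tau_*)=:c^2$. Also $c^2\leq J(-\infty)=1$. Thus
\[
(\partial_\tau\log W)^2\geq4c^2-\tfrac{16}{d(d+1)}W.
\]
The right side of \eqref{sech} satisfies this with equality and has the same maximum as $W$. Integrating on each side of $\tau_*$ gives \eqref{sech}.
\end{proof}

Define
\[
A_2=(w-1)^2+\dot w,\qquad A_1=A_2+4\dot w-\tfrac4dW.
\]
Lemma \ref{lW} gives $A_1\geq A_2>0$ for all $d\geq1$.

\begin{lemma}\label{lA}
If $d\geq2$, then $A_1A_2\geq r^4$.
\end{lemma}
\begin{proof}
Put
\[
\theta=\tfrac h{h+1},\qquad D=\tfrac{2W}{d+2},\qquad X=\dot w-D,\qquad n=w+\tfrac12,\qquad e=X-n.
\]
By Lemma \ref{lW}, $X>0$ and $D=(h+1)(1-\Gamma)$ with $\frac1{2h+4}\leq\Gamma<1$. By \eqref{ode},
\begin{gather*}
A_2=(n-\tfrac32)^2+X+D,\qquad A_1=(n-\tfrac32)^2+5X+(1+2\theta)D,\\
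r^2=n^2-e+\tfrac14+D-h(h-D).
\end{gather*}
Let $q_\pm=n^2\pm2n+\frac94$. These are positive, and $q_+q_-\geq(n^2+\frac14)^2$.

\emph{Case 1: $e\geq0$.} Then $A_2\geq q_-+D$, $A_1\geq q_++(1+2\theta)D$, and
\[
r^2\leq B:=n^2+\tfrac14+D-h(h-D).
\]
If $h(h-D)\geq0$, the Cauchy--Schwarz inequality gives $\sqrt{A_1A_2}\geq n^2+\frac14+D\geq B$. Otherwise put $a=\theta D=h(1-\Gamma)$ and $a'=h^2\Gamma=a+h(h-D)$, so that $0<a'<a$. Then
\[
(q_-+D)(q_++D+2a)-B^2=(2+a')\big(2n^2+\tfrac52+2D+2a-a'\big)-(2n+a)^2.
\]
This is nonnegative, because $(2n+a)^2\leq(2+a')(2n^2+a^2/a')$ and
\[
a^2/a'=(1-\Gamma)^2/\Gamma\leq(2h+4)(1-\Gamma)\leq2D+2.
\]

\emph{Case 2: $e<0$.} Then $n>X>0$. Put
\[
E=r^2-nX-(1+\tfrac\theta2)D=-(n+1)e+\tfrac14-h^2+(h-\tfrac\theta2)D.
\]
From \eqref{ode} we get $\dot X=(2n+1)X+2D-2r^2$, and hence
\[
\dot e=-2E-(1+\theta)D,\qquad \dot E=-\dot ne+2(n+1)E+(1+\theta)(n+1-\theta w)D.
\]
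If $e<0<E$ at some point, these signs persist for larger $r$, and $\dot E\geq2(n+1)E$ there. Since $n\sim r$, the function $E$ would grow exponentially in $r$, whereas $E\leq r^2$. Hence $E\leq0$. Since $X<n$,
\[
X^{-2}\big((n-\tfrac32)^2+X\big)\big((n-\tfrac32)^2+5X\big)\geq n^{-2}q_-q_+\geq n^2.
\]
By Cauchy--Schwarz, $\sqrt{A_1A_2}\geq nX+\sqrt{1+2\theta}\,D\geq nX+(1+\frac\theta2)D\geq r^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tspec}]
Suppose $\phi\neq0$. We may assume that $\phi$ is real and is a radial function times one spherical harmonic of degree $j$. For $d=1$ this means that $\phi$ is even ($j=0$) or odd ($j=1$).

If $\omega>1$, Levinson's asymptotic theorem for ODEs shows that, after normalization,
\begin{equation}\label{asy}
\phi\sim r^{-(d-1)/2}e^{-qr}(1,-1),\qquad q=\sqrt{1+\omega},
\end{equation}
and that this relation may be differentiated. The other three solutions of the radial system at infinity, and their combinations, are not in $L^2$.

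\emph{Step 1: $\omega>1$ and $j\geq1$.} Let $(r_0,\infty)$ be the largest interval on which $\phi_1>0>\phi_2$. If $r_0=0$ or $\phi_1(r_0)=0$, the form of $L_+$ at $\phi_11_{r>r_0}$ equals $\omega\int_{r>r_0}\phi_1\phi_2<0$. If $\phi_2(r_0)=0$, the same holds for $L_-$ at $\phi_21_{r>r_0}$. Both are impossible, since $L_\pm\geq0$ in degree $j\geq1$.

\emph{Step 2: $\omega\leq1$, and either $j\geq1$ or $d=1$.} Let $Z=\operatorname{span}\{\Lambda Q,\partial_1Q,\dots,\partial_dQ\}\subset Q^\perp$. By \eqref{eig} and \eqref{alg}, $\phi_1\perp Q$ and $\phi_2\perp Z$. For $f=t\phi_1+f_0$ with $f_0\in Z$, it follows that
\begin{equation}\label{minmax}
(L_+f,f)=t^2\omega^2(L_-^{-1}\phi_1,\phi_1)\leq(L_-^{-1}f,f).
\end{equation}
In particular $\phi_1\notin Z$.

If $d=1$, then $V=3\sech^2(2y)$. Thus $(L_-^{-1}f,f)<\|f\|^2$ for nonzero $f\perp Q$, and $L_+$ has exactly two eigenvalues below $1$. But \eqref{minmax} makes $L_+-1$ negative on a three dimensional space.

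If $d\geq2$, the substitution $f\mapsto r^hf$ turns the forms of $L_--1$ and $L_+-1$ in degree $j$ into those of
\[
-\partial_\tau^2+(h+j)^2-W\qquad\text{and}\qquad-\partial_\tau^2+(h+j)^2-(1+\tfrac4d)W.
\]
The negative eigenvalues of $-\partial_\tau^2-m(m+1)c^2\sech^2(c\tau)$ are $-c^2(m-i)^2$, for integers $0\leq i<m$. By \eqref{sech}, we may compare the first operator with some $m<h+1$, and the second with some $m<h+2$. Hence $L_--1$ is positive for $j\geq1$, while $L_+-1$ has at most one negative direction for $j=1$ and none for $j\geq2$. By \eqref{minmax}, it has at least two if $j=1$ and at least one if $j\geq2$. This is a contradiction.

\emph{Step 3: the remaining radial cases.} Define the smooth radial function $\zeta$ by $\partial_\tau(\phi_2/Q)=-\omega r^2\zeta$. The second equation in \eqref{eig} reads $\phi_1=Q(\dot\zeta-2w\zeta)$. Put
\[
\mathcal L=r^2Q^{-1}L_+Q=-\partial_\tau^2+(2w+2)\partial_\tau-\tfrac4dW,\qquad \mathcal A=\mathcal L+6\dot w-4w.
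\]
Expanding both sides with \eqref{ode} verifies the identity
\[
\partial_\tau\big[r^{-2}\mathcal L(\dot\zeta-2w\zeta)\big]=(\partial_\tau-2w)\big[r^{-2}\mathcal A\dot\zeta\big].
\]
By the first equation in \eqref{eig}, the left side equals $-\omega^2r^2\zeta$. Put
\[
\alpha=r^hQ\dot\zeta,\qquad\beta=\omega^{-1}r^{h-2}Q\,\mathcal A\dot\zeta,\qquad\varphi=r^{h+2}Q.
\]
Then $\partial_\tau(\varphi\beta)=-\omega\varphi^2\zeta$, and consequently
\begin{equation}\label{red}
-\ddot\alpha+A_1\alpha=\omega r^2\beta,\qquad-\ddot\beta+A_2\beta=\omega r^2\alpha.
\end{equation}
As $r\to0$, $\alpha=O(r^{h+2})$ and $\beta=O(r^h)$. At infinity both grow at most polynomially, so
\begin{equation}\label{ab}
\omega r^2Q\zeta=-\dot\phi_2-z\phi_2,\qquad\alpha=r^h(\phi_1+2wQ\zeta),\qquad\beta=\frac\omega\varphi\int_\tau^\infty\varphi^2\zeta\,d\tau'.
\end{equation}

Suppose $\omega>1$. By \eqref{asy} and \eqref{ab}, $Q\zeta\sim-\frac{\phi_1}{(q+1)r}$ and $\alpha\sim\frac{q-1}{q+1}r^h\phi_1$. So $\alpha$ and $-\beta$ are positive for large $\tau$ and tend to zero. By \eqref{red}, both are convex as long as both are positive. They are therefore positive and decreasing on all of $\R$. This contradicts $\alpha(-\infty)=0$.

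Suppose $\omega\leq1$ and $d\geq2$. Then $\phi$ and $\partial_r\phi$ are $O(r^{2-d})$. Indeed, they decay exponentially if $\omega<1$. If $\omega=1$, then $\phi_1-\phi_2$ and $\Delta(\phi_1+\phi_2)$ decay exponentially. By \eqref{ab}, $\alpha$ and $\beta$ are $O(r^{-h})$ at infinity, so they are bounded on $\R$. By \eqref{red} and Lemma \ref{lA},
\[
\tfrac12\partial_\tau^2(\alpha^2+\beta^2)\geq\dot\alpha^2+\dot\beta^2.
\]
A bounded convex function on $\R$ is constant. Hence $\alpha$ is constant, and so $\alpha=0$. It follows in turn that $\beta=0$, $\zeta=0$ and $\phi=0$.
\end{proof}

\subsection{A conserved norm at the $L^2$ level}
Give $L^2_c\cap H^1$ the inner product $(Lv,v')$. By \eqref{coer} and the Lax--Milgram theorem, $\cH$ maps this space isomorphically onto $P_cH^{-1}$. Since $(L\cH^{-1}v,v')=(iv,v')$, the operator $\cH$ is skew-adjoint and invertible for this inner product. Define
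\[
\cN(v)=(L|\cH|^{-1}v,v).
\]

\begin{lemma}\label{lN}
The form $\cN$ extends to $L^2_c$, is invariant under $e^{s\cH}$, and satisfies $\cN(v)\sim\|v\|^2$. There is a symmetric operator $K$ such that
\begin{equation}\label{K}
\cN(v)=\|v\|^2+(Kv,v)\quad(v\in L^2_c),\qquad\|\chi^{-1}Kv\|_{H^1}\lesssim\|\chi v\|.
\end{equation}
Moreover $(\cV v,v)+(Kv,\cH v)=0$ for $v\in L^2_c\cap H^1$.
\end{lemma}
\begin{proof}
Invariance is clear. The norms of $v$ and $|\cH|^{-1}v$ in our inner product are equivalent to $\|v\|_{H^1}$ and $\|v\|_{H^{-1}}$. Interpolation gives $\cN(v)\sim\|v\|^2$.

For real $a$ let $\mathcal R(a)=(a-\cH)^{-1}P_c$ and $\mathcal R_0(a)=(a-\cH_0)^{-1}$. The operators $\mathcal R(a)$ are uniformly bounded on $L^2$. Since $L=i\cH$ and $|\cH|^{-1}=\frac2\pi\int_0^\infty(a^2-\cH^2)^{-1}da$,
\[
\cN(v)=\frac1\pi\int_0^\infty\big(i[\mathcal R(a)+\mathcal R(-a)]v,v\big)\,da.
\]
The same formula with $\mathcal R_0$ gives $\|v\|^2$. By the resolvent identity, we may take $K$ to be the symmetric part of
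\[
\frac i\pi\int_\R\mathcal R_0\cV(P_c+\mathcal R\cV)\mathcal R_0\,da.
\]
With either weight $\chi^{\pm1}$, the operator $\mathcal R_0(a)$ has norm $O(\langle a\rangle^{-1})$ on $L^2$ and $O(\langle a\rangle^{-1/2})$ from $L^2$ to $H^1$. The middle factor is uniformly bounded from $\chi^{-1}L^2$ to $\chi L^2$. The same holds for the adjoints, and \eqref{K} follows. The last identity follows by differentiating $\cN(e^{s\cH}v)$ for $v\in H^2$, and then by density.
\end{proof}

\section{Decomposition of the solution near $\Sigma$}
We impose the $2d+3$ conditions
\begin{equation}\label{orth}
(\epsilon,f)=0\qquad\text{for } f\in\{|y|^2Q,\ y_jQ,\ i\Lambda Q,\ i\partial_jQ,\ i\varrho\}.
\end{equation}
The tangent space of $\Sigma$ at $Q$ is spanned by $\Lambda Q$, $\partial_jQ$, $i|y|^2Q$, $iy_jQ$ and $iQ$. Its pairing with the functions in \eqref{orth} is triangular and invertible, because
\[
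(\Lambda Q,|y|^2Q)=-\|yQ\|^2,\quad(\partial_jQ,y_jQ)=-\tfrac12\|Q\|^2,\quad(Q,\Lambda Q)=0,\quad(Q,\varrho)=\tfrac12\|yQ\|^2.
\]
Also $g_nQ\to Q$ implies $g_n\to1$. By the implicit function theorem, every function $u$ sufficiently close to $\Sigma$ has a unique decomposition
\[
u=g(Q+\epsilon),\qquad\|\epsilon\|\sim\dist(u,\Sigma),
\]
satisfying \eqref{orth}. No smallness of $b$ is required. Along a solution, the parameters of $g$ are absolutely continuous in time.

Conservation of mass gives
\begin{equation}\label{nu}
\nu:=2(\epsilon,Q)=\delta-\|\epsilon\|^2.
\end{equation}
We have $\epsilon=\epsilon^c+\nu\psi$, where $\epsilon^c=P_c\epsilon$ and $\psi$ is the element of $\mathcal Z$ that satisfies \eqref{orth} and $2(\psi,Q)=1$.

Introduce the time $ds=\lambda^{-2}dt$. A direct computation gives
\begin{equation}\label{eps}
\epsilon_s=\cH\epsilon+iR-i\cM(Q+\epsilon),\qquad R=F(Q+\epsilon)-F(Q)-F'(Q)\epsilon,
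\end{equation}
where
\begin{gather*}
\cM=m_1+m_2\cdot y+im_3\cdot\nabla+im_4\Lambda-\tfrac\mu4|y|^2,\\
m_4=\tfrac{\lambda_s}\lambda+b,\qquad\mu=b_s+b^2-2bm_4.
\end{gather*}
The coefficients $m=(m_1,\dots,m_4,\mu)$ are real. The functions $\ell=1/\lambda$ and $k=b/\lambda$ solve the linear system
\begin{equation}\label{hill}
\ell_s=k-m_4\ell,\qquad k_s=\mu\ell+m_4k.
\end{equation}

Taylor's formula gives
\begin{equation}\label{R}
|R|\lesssim\begin{cases}\chi^2|\epsilon|^2+|\epsilon|^{p-1},&d\leq3,\\ \min\big(|\epsilon|^{p-1},\,Q^{4/d-1}|\epsilon|^2\big),&d\geq4.\end{cases}
\end{equation}
Hence the pairings of $R$ with elements of $\mathcal Z$ and $i\mathcal Z$ are $O(\cE)$, where
\[
\cE=\|\chi\epsilon\|^2+1_{d\leq3}\|\epsilon\|_{L^p}^p.
\]
Now pair \eqref{eps} with the functions $f$ in \eqref{orth}. By \eqref{alg}, $(\cH\epsilon,f)=0$, except that $(\cH\epsilon,i\Lambda Q)=\nu$. Therefore
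\begin{equation}\label{mod}
|m|\lesssim|\nu|+\cE,\qquad|\mu-c_0\nu|\lesssim\cE+\|\epsilon\||\nu|,\qquad c_0=4\|yQ\|^{-2}.
\end{equation}

The propagator of $i\partial_s=1-\Delta+\cM$ is
\[
\cU(s,s')=g(s)^{-1}e^{i(t(s)-t(s'))\Delta}g(s').
\]
Let $\cD f=\int_0^s\cU(s,s')f(s')\,ds'$. Let $\cU_0(s)=e^{s\cH_0}$, and let $\cD_0$ be its Duhamel operator. Then
\begin{equation}\label{duh}
\epsilon=\cU(s,0)\epsilon(0)+\cD(\cV\epsilon+iR-i\cM Q).
\end{equation}
The change of variables \eqref{group} preserves Strichartz norms. So $\cU$ and $\cD$ satisfy the Strichartz estimates of \cite{KT} with the usual constants, whatever the parameters are.

Until the end of Section \ref{salm} we assume that the decomposition holds on an $s$-interval $I=[0,s_1]$, and that
\begin{equation}\label{H}
\|\epsilon(s)\|^2+|\delta|\leq\sigma^2\quad\text{on }I,\qquad|I|\leq c_1/\sigma.
\end{equation}
Here $\sigma$ is small and $c_1=c_1(d)>0$ is fixed in Lemma \ref{lcomp}. All $o(\cdot)$ terms refer to $\sigma\to0$, and are uniform over such solutions.

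On an interval $J\subset I$ of length at most one, \eqref{duh} and \eqref{mod} give
\[
\|\epsilon\|_{L^p_{s,y}}\lesssim\sigma+\|\epsilon\|_{L^p_{s,y}}^{p-1}+\|\epsilon\|_{L^p_{s,y}}^p.
\]
A continuity argument then yields
\begin{equation}\label{unit}
\|\epsilon\|_{L^p(J\times\R^d)}\lesssim\sigma,\qquad\int_J|m|\,ds\lesssim\sigma^2.
\end{equation}

\begin{lemma}\label{lcomp}
If $c_1$ is small enough, the following hold.
\begin{enumerate}
\item On a fixed interval $[0,T]\subset I$, the operators $\chi\cU(\cdot,0):L^2_y\to L^2_{s,y}$ and $\chi\cD\chi:L^2_{s,y}\to L^2_{s,y}$ converge in norm, as $\sigma\to0$, to $\chi\cU_0$ and $\chi\cD_0\chi$. Both limits are compact.
\item If $d\geq3$, then $\chi(\cD-\cD_0)\chi$ has norm $o(1)$ on $L^2(I\times\R^d)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The integral kernel of $\cU(s,s')$ has constant modulus $|4\pi B|^{-d/2}$, where
\[
B=\ell(s)\ell(s')\int_{s'}^s\ell^{-2}.
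\]
This is the first component of the solution of \eqref{hill} with data $(0,1)$ at $s'$. By \eqref{unit} and Gronwall's inequality, $|B|\geq\frac12|s-s'|$ on $I$ if $c_1$ is small. Likewise $B/(s-s')\to1$ when $|s-s'|$ is bounded.

For Schwartz $f$,
\[
\big(\cU(s,s')-\cU_0(s-s')\big)f=-i\int_{s'}^s\cU(s,a)\cM(a)\cU_0(a-s')f\,da.
\]
So $\cU(s,s')-\cU_0(s-s')\to0$ strongly, uniformly for bounded $|s-s'|$. Consequently, for $T^{-1}\leq|s-s'|\leq T$, the kernels of $\chi\cU\chi$ converge weakly in $L^2$ to those of $\chi\cU_0\chi$. Their $L^2$ norms converge too. Hence the convergence holds in Hilbert--Schmidt norm.

For $|s-s'|\leq T^{-1}$ we use $\|\chi\cU\chi\|\leq1$, and for $|s-s'|\geq T$ we use $\|\chi\cU\chi\|\lesssim|s-s'|^{-d/2}$. Schur's test gives (2) and the statements about $\chi\cD\chi$. It also shows that $\Phi\Phi^*$ converges in norm to a compact operator, where $\Phi=\chi\cU(\cdot,0)$. So $\|(1-\Pi)\Phi\|$ is eventually as small as we please for a suitable finite rank projection $\Pi$. Since $\Phi^*$ converges strongly, $\Pi\Phi$ converges in norm. This proves (1).
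\end{proof}

The next two sections prove the following estimate.

\begin{theorem}\label{tdec}
Under \eqref{H},
\[
\int_I\cE\,ds=o(\sigma),\qquad\int_I\int|R|\big(|\epsilon|+|K\epsilon^c|\big)\,dy\,ds=o(\sigma^2).
\]
\end{theorem}

\section{Local decay when $d\leq3$}
Complexify $L^2_c$ by allowing $v_1$ and $v_2$ to be complex. If $\cH v=\pm i\omega v$, then $(v_1,\mp iv_2)$ solves \eqref{eig}. By Theorem \ref{tspec} and Lemma \ref{lN}, $e^{s\cH}$ is therefore a unitary group for $\cN$ with no eigenvalues.

By Duhamel's formula and Lemma \ref{lcomp}, the map $v\mapsto\chi e^{s\cH}v$ is compact from $L^2_c$ to $L^2([0,1]\times\R^d)$. The RAGE theorem \cite[Theorem XI.115]{RS} gives
\begin{equation}\label{rage}
\int_0^T\|\chi e^{s\cH}v\|^2ds\leq\kappa(T)\,T\|v\|^2\quad(v\in L^2_c),\qquad\lim_{T\to\infty}\kappa(T)=0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{tdec} for $d\leq3$]
Fix $T$, and take any sequence of solutions satisfying \eqref{H} on $[0,T]$ with $\sigma\to0$. Along a subsequence, $\epsilon(0)/\sigma\rightharpoonup v$ with $\|v\|\leq1$. Since $|\nu|\leq\sigma^2$, we have $v\in L^2_c$.

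For every $\kappa>0$ we have $|R|\leq\kappa|\epsilon|+C_\kappa|\epsilon|^{p-1}$. By \eqref{unit}, the terms $R$ and $\cM Q$ thus contribute $o(\sigma)$ to \eqref{duh} in $L^\infty_sL^2_y$. By Lemma \ref{lcomp}(1), $\chi\epsilon/\sigma$ converges strongly in $L^2([0,T]\times\R^d)$ along a subsequence, and the limit is $\chi e^{s\cH}v$. Hence
\[
\int_0^T\|\chi\epsilon\|^2ds\leq\big(\kappa(T)+o(1)\big)T\sigma^2.
\]
Divide $I$ into intervals of length $T$ and one shorter interval. Letting $\sigma\to0$ and then $T\to\infty$, we get $\int_I\|\chi\epsilon\|^2=o(\sigma)$.

Let $f=|\epsilon|+|K\epsilon^c|$. By \eqref{K} and \eqref{unit},
\[
\int_I\|\chi f\|^2=o(\sigma),\qquad\int_I\int f^p\lesssim\sigma^{p-1}.
\]
Since $p>3$, this proves the first bound. For any $A>0$, \eqref{R} gives
\[
|R|f\lesssim\chi^2f^3+f^p\leq A\sigma\chi^2f^2+\big((A\sigma)^{3-p}+1\big)f^p.
\]
The integral of the right side is $A\,o(\sigma^2)+O(A^{3-p}\sigma^2)+O(\sigma^{p-1})$. Letting $\sigma\to0$ and then $A\to\infty$ proves the second bound.
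\end{proof}

\section{A long time Strichartz estimate when $d\geq4$}
In high dimensions the nonlinearity is too rough for \eqref{rage} to suffice. We use an integrated decay estimate instead.

\begin{lemma}\label{lkato}
For $d\geq4$,
\[
\Big\|\chi\int_0^se^{(s-s')\cH}P_c\chi f(s')\,ds'\Big\|_{L^2([0,\infty)\times\R^d)}\lesssim\|f\|_{L^2([0,\infty)\times\R^d)}.
\]
\end{lemma}
\begin{proof}
Complexify as above. By Plancherel's theorem, it suffices to bound $\chi(z-\cH)^{-1}P_c\chi$ uniformly for $\operatorname{Re}z>0$. It is bounded near $z=0$, since $\cH$ is invertible on $L^2_c$. Away from $z=0$ we may drop $P_c$. Write
\[
\chi(z-\cH)^{-1}\chi=\big(1-\Theta(z)\chi^{-2}\cV\big)^{-1}\Theta(z),\qquad\Theta(z)=\int_0^\infty e^{-zs}\chi\cU_0(s)\chi\,ds.
\]
The integral converges in norm for $\operatorname{Re}z\geq0$. So $\Theta$ is compact, continuous on that half plane, and tends to zero at infinity. By the Fredholm alternative, it remains to show that $1-\Theta(z)\chi^{-2}\cV$ is injective for $z\neq0$.

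An element of the kernel has the form $\chi v$, where $v=(z+0-\cH_0)^{-1}\cV v$. Thus $\cH v=zv$. If $\operatorname{Re}z>0$, then $v\in L^2$, so $v=0$. If $z=\pm i\omega$, we obtain a solution $\phi$ of \eqref{eig}. Consider its component along a spherical harmonic of degree $j$.

If $\omega<1$, the component is in $L^2$. If $\omega=1$, it is $O(r^{2-d-j})$, so it is in $L^2$ unless it is radial. If $\omega>1$, it equals
\[
c\,r^{-(d-1)/2}e^{\pm i\sqrt{\omega-1}\,r}(1,1)
\]
for one choice of sign, up to an error that is smaller, together with its derivative, by a factor $O(1/r)$. The flux $r^{d-1}\operatorname{Im}(\bar\phi_1\partial_r\phi_1+\bar\phi_2\partial_r\phi_2)$ is constant and vanishes at the origin. So $c=0$, and the component is in $L^2$. In every case Theorem \ref{tspec} gives $\phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tdec} for $d\geq4$]
All spacetime norms are over $I\times\R^d$. Put $2^*=\frac{2d}{d-2}$ and $Y=\|\epsilon\|_{L^2_sL^{2^*}_y}$, which is finite by the local theory. By \eqref{R}, \eqref{mod} and \eqref{H},
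\begin{equation}\label{src}
\|R\|_{L^2_sL^{2d/(d+2)}_y}\lesssim\sigma^{4/d}Y,\qquad\|m\|_{L^2_s}+\|\nu\|_{L^2_s}\lesssim\sigma^{3/2}.
\end{equation}
Write $\epsilon=\epsilon'+\epsilon''$, where $\epsilon''=\cD_0\cV\epsilon$ and, by \eqref{duh},
\[
\epsilon'=\cU(s,0)\epsilon(0)+\cD(iR-i\cM Q)+(\cD-\cD_0)\cV\epsilon.
\]
The endpoint Strichartz estimate, \eqref{src} and Lemma \ref{lcomp}(2) give
\[
\|\chi\epsilon'\|_{L^2_{s,y}}\lesssim\sigma+o(1)Y.
\]
Next, $\epsilon''_s=\cH\epsilon''+\cV\epsilon'$ and $\epsilon''(0)=0$. Lemma \ref{lkato} bounds $\chi P_c\epsilon''$ by $\chi\epsilon'$ in $L^2_{s,y}$. The remaining part is $(1-P_c)\epsilon''=\nu\psi-(1-P_c)\epsilon'$. Therefore
\[
\|\chi\epsilon\|_{L^2_{s,y}}\lesssim\sigma+o(1)Y.
\]
Applying the Strichartz estimate to \eqref{duh} now gives $Y\lesssim\sigma+o(1)Y$, so $Y\lesssim\sigma$. Thus $\int_I\cE\lesssim\sigma^2$. Finally, $\|K\epsilon^c\|_{L^{2^*}}\lesssim\|\chi\epsilon\|$ by \eqref{K}, so \eqref{src} bounds the second integral by $O(\sigma^{2+4/d})$.
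\end{proof}

\section{Almost conservation of the norm}\label{salm}
Put $\widetilde\cN=\|\epsilon\|^2+(K\epsilon^c,\epsilon^c)$. By \eqref{K} and \eqref{nu},
\begin{equation}\label{Nt}
\widetilde\cN=\cN(\epsilon^c)+O(\sigma^3),\qquad\nu=\delta-\widetilde\cN+O(\|\chi\epsilon\|^2).
\end{equation}

\begin{theorem}\label{talm}
Under \eqref{H}, $\sup_{s\in I}|\widetilde\cN(s)-\widetilde\cN(0)|=o(\sigma^2)$.
\end{theorem}
\begin{proof}
The assertion passes to $L^2$ limits of solutions. So we may assume that $u_0$ is Schwartz. Then $u$, $xu$ and $\nabla u$ are continuous with values in $L^2$, and so is $\nabla\epsilon$. By \eqref{duh} and \eqref{eps},
\begin{align*}
\tfrac12\partial_s\|\epsilon\|^2&=(\cV\epsilon+iR-i\cM Q,\ \epsilon),\\
\tfrac12\partial_s(K\epsilon^c,\epsilon^c)&=\big(K\epsilon^c,\ \cH\epsilon^c+P_c[iR-i\cM(Q+\epsilon)]\big).
\end{align*}
We have $(\cV\epsilon,\epsilon)=(\cV\epsilon^c,\epsilon^c)+O(|\nu|\|\chi\epsilon\|)$. By Lemma \ref{lN}, the quadratic terms in $\epsilon^c$ cancel. The weight and the derivative gained in \eqref{K} absorb the operator $\cM$. Using \eqref{mod}, we obtain
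\[
|\partial_s\widetilde\cN|\lesssim\int|R|\big(|\epsilon|+|K\epsilon^c|\big)\,dy+\sigma^2\|\chi\epsilon\|+\sigma\cE.
\]
By Theorem \ref{tdec} and the Cauchy--Schwarz inequality, each term has integral $o(\sigma^2)$ over $I$.
\end{proof}

\section{Proof of Theorem \ref{tloc}}
Let $u_0=g(Q+\epsilon_0)$ be the decomposition of the data, and let $b_0$ be the parameter $b$ of $g$.

\begin{theorem}\label{texit}
There is $B_0=B_0(d)$ with the following property. For each $\kappa>0$ there are $\sigma_0,C>0$ such that, if
\[
\|\epsilon_0\|^2+|\delta|\leq\sigma^2,\qquad0<\sigma\leq\sigma_0,
\]
and either
\[
\text{\rm(i)}\quad\cN(P_c\epsilon_0)-\delta\geq\kappa\sigma^2\qquad\text{or}\qquad\text{\rm(ii)}\quad b_0\leq-B_0\sigma,
\]
then $S(u)\leq C/\sigma$.
\end{theorem}
\begin{proof}
Fix $T\geq1$, to be chosen below, and a large constant $A=A(d)$. Consider the maximal interval starting at $s=0$ on which $s\leq T/\sigma$ and $\|\epsilon\|^2+|\delta|\leq A^2\sigma^2$. Each compact part of it is covered by $O(AT)$ intervals on which \eqref{H} holds with $A\sigma$ in place of $\sigma$. By Theorem \ref{talm} and \eqref{Nt},
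\[
\cN(\epsilon^c(s))=\cN(P_c\epsilon_0)+o(\sigma^2).
\]
Hence $\|\epsilon(s)\|\lesssim\sigma$, with a constant independent of $A$ and $T$ once $\sigma$ is small. For large $A$, the interval can therefore end only at $s=T/\sigma$ or at $t=T_+$.

If it ends at $t=T_+$, then \eqref{unit} gives
\[
S(u)=\int\|Q+\epsilon\|_{L^p}^p\,ds\lesssim T/\sigma,
\]
as desired. So suppose that the decomposition exists on $[0,T/\sigma]$. Then $\ell=1/\lambda$ is positive there.

Put $\bar\mu=c_0\sigma^{-2}(\delta-\cN(P_c\epsilon_0))$, which is bounded in terms of $d$. By \eqref{mod}, \eqref{Nt}, \eqref{unit} and Theorems \ref{tdec} and \ref{talm},
\[
\int_0^{T/\sigma}|\mu-\sigma^2\bar\mu|\,ds=o(\sigma),\qquad\int_0^{T/\sigma}|m_4|\,ds=o(1).
\]
Write \eqref{hill} for the pair $(\ell,k/\sigma)$ in the time $\tau=\sigma s\in[0,T]$. By Gronwall's inequality, its fundamental matrix differs by $o(1)$ from that of
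\begin{equation}\label{lim}
\ell_{\tau\tau}=\bar\mu\ell.
\end{equation}
The initial data are a positive multiple of $(1,b_0/\sigma)$.

In case (i), $\bar\mu\leq-c_0\kappa$. Choose $T\geq2\pi/\sqrt{c_0\kappa}$. Every solution of \eqref{lim} whose data has length one then takes a value below $-c$ on $[0,T]$, where $c=c(\kappa,d)>0$. So $\ell$ takes a negative value when $\sigma$ is small, a contradiction.

In case (ii), choose $\tau_0=\tau_0(d)\leq1$ so small that the solutions of \eqref{lim} with data $(1,0)$ and $(0,1)$ are at most $2$ and at least $\tau_0/2$, respectively, at $\tau_0$. For small $\sigma$,
\[
\ell(\tau_0)/\ell(0)\leq3-B_0\tau_0/4.
\]
This is negative if $B_0>12/\tau_0$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tloc}]
Let $\sigma_1^2=\|\epsilon_0\|^2+|\delta|$. This is $O(\eta_*)$, so it is as small as we wish. By Lemma \ref{lN} and \eqref{nu},
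\[
\cN(P_c\epsilon_0)\geq2c\|\epsilon_0\|^2-O(\sigma_1^4)
\]
for some $c=c(d)\in(0,1)$.

If $\delta>c\|\epsilon_0\|^2$, then $\sigma_1^2\lesssim\delta$. Otherwise, provided $\sigma_1>0$, condition (i) holds with $\sigma=\sigma_1$ and $\kappa=c/4$, so $\sigma_1\lesssim S(u)^{-1}$. In all cases $\sigma_1^2\lesssim\delta_++S(u)^{-2}$.

Let $b_-=\max(-b_0,0)$. If $b_->B_0\sigma_1$, apply (ii) with $\sigma=\min(b_-/B_0,\sigma_0)\geq\sigma_1$. This gives $\min(b_-,1)\lesssim S(u)^{-1}$. We conclude that
\begin{equation}\label{fin}
\|\epsilon_0\|^2+\min(b_-,1)^2\lesssim\delta_++S(u)^{-2}.
\end{equation}
Replacing $b_0$ by $\max(b_0,0)$ moves $gQ$ into $\Sigma_+$, and changes it by $O(\min(b_-,1))$ in $L^2$. So \eqref{fin} implies \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume $\delta\leq\delta_0$. By \eqref{claim}, $\dist(u(t),\Sigma)\leq\eta_*$ for all $t$. Conjugation preserves \eqref{orth} and changes the sign of $b$. Applying \eqref{fin} to $u(t+\cdot)$ and to $\bar u(t-\cdot)$ gives
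\[
\dist(u(t),\Sigma_0)^2\lesssim\|\epsilon\|^2+\min(|b|,1)^2\lesssim\delta+\Big(\int_{T_-}^t\!\int|u|^p\Big)^{-2}.
\]
The last term tends to zero as $t\nearrow T_+$. It vanishes identically if $u$ also blows up backward.
\end{proof}

\section{Optimality}\label{sopt}
\begin{theorem}\label{topt}
If $u$ blows up forward in time, then, uniformly as $\delta\to0$,
\begin{equation}\label{sharp}
\cN(P_c\epsilon_0)\leq(1+o(1))\,\delta.
\end{equation}
The constant $1$ cannot be lowered. In \eqref{main}, neither $\delta_+$ nor $S(u)^{-2}$ can be replaced by a quantity of smaller order.
\end{theorem}
\begin{proof}
By Theorem \ref{tmain}, $\sigma^2:=\|\epsilon_0\|^2+\delta\lesssim\delta$. Since $S(u)=\infty$, condition (i) of Theorem \ref{texit} fails for each $\kappa>0$ once $\delta>0$ is small. This proves \eqref{sharp}.

Next, take a nonzero Schwartz function $f\in L^2_c$ and $\kappa>0$. Put
\[
u_0=Q+\sigma f+a\sigma^2\psi,\qquad a=(1+\kappa)(Lf,f)-\|f\|^2.
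\]
Then $\delta=(1+\kappa)\sigma^2(Lf,f)+O(\sigma^3)$. Let $E(u)=\frac12\|\nabla u\|^2-\frac1p\|u\|_{L^p}^p$. Since $E(Q)=0$ and $Q$ is a critical point of $2E+M$,
\[
2E(u_0)=\sigma^2(Lf,f)-\delta+o(\sigma^2)<0
\]
for small $\sigma$. The data have finite variance, so $u$ blows up in finite time \cite{Gl}. On the other hand, $\dist(u_0,\Sigma)\sim\sigma\sim\delta^{1/2}$. This shows that the term $\delta_+$ is optimal.

Now take $f=P_c\big[n^{-d/2}f_0(\cdot/n)\big]$, with $f_0$ Schwartz and $\|f_0\|=1$. As $n\to\infty$, both $\|\nabla f\|$ and $\|\chi f\|$ tend to zero. So $(Lf,f)$ and $\cN(f)$ both tend to $1$. Since $\kappa$ is arbitrary, the constant in \eqref{sharp} is optimal.

Finally, let $u_0=e^{-ib|x|^2/4}Q$ with $b<0$ small. Then $\delta=0$, $\epsilon\equiv0$ and $\ell=1+bs$. Hence $S(u)=\|Q\|_{L^p}^p/|b|$, while $\dist(u_0,\Sigma_+)\sim|b|$. So the term $S(u)^{-2}$ is optimal.
\end{proof}

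\end{document}
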